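\documentclass[10pt]{amsart}
\usepackage{amssymb}

\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\bT{\mathbf{T}}
\def\bD{\mathbf{D}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\one{\mathbf{1}}
\def\d{\partial}
\def\grad{\nabla}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Point charges in a thin box and the Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive large, fully nonlinear solutions of the Vlasov-Poisson system from Newton's equations for $N$ point particles in space dimension $3$. The force is the exact Coulomb or Newton force, with no cutoff and no noise. The particles move in a periodic box of unit length and of volume at most $N^{-2/7-\eps}$, which may still be many interparticle distances thick. The limit is the Vlasov-Poisson system with planar symmetry, on any finite time interval. Our main estimate bounds the $N$-particle distribution, off a set of small probability, by an arbitrarily small power of $N$ times the tensorized Vlasov solution. It implies propagation of chaos in total variation for $o(N/\log N)$ particles, convergence of trajectories, and a central limit theorem. The case of a box of fixed size remains open.
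\end{abstract}

\maketitle

\section*{Introduction}

Collisionless plasmas and large self-gravitating systems are described by the Vlasov-Poisson system
\begin{equation}\label{VP}
\d_tf+v\cdot\grad_xf+E\cdot\grad_vf=0\,,\qquad E=K*\rho\,,\qquad\rho=\int_{\bR^3}f\,dv\,.
\end{equation}
Here $f(t,x,v)$ is the distribution function and $K$ is the Coulomb or Newton force, which is of order $|x|^{-2}$ at the origin.

This system is expected to follow from Newton's equations for $N$ point particles as $N\to\infty$. For Lipschitz forces this is a theorem \cite{NW,BH,Dob}, which can be expressed with empirical measures or with the BBGKY hierarchy \cite{Spohn}. Golse, Mouhot and Ricci \cite{GMR} related the two formulations, proved stability estimates uniform in $N$, and pointed to the Coulomb force as the open case.

Since then the class of admissible forces has grown. It includes singularities $|x|^{-\alpha}$ with $\alpha<1$ \cite{HJ}, bounded forces \cite{JW}, and locally square integrable forces \cite{BDJ}. Duerinckx and Jabin \cite{DJ} went slightly beyond $L^2_{loc}$ and reached the Coulomb force in dimension $2$. They also observe that their method cannot reach dimension $3$, where the force fails to belong to $H^{-1/2}_{loc}$.

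For the Coulomb force in dimension $3$, the limit is known with a cutoff, at distances close to $N^{-1/3}$ \cite{LP} or $N^{-5/12}$ \cite{FP}. The analogous limit is also known with noise \cite{FW}; vanishing noise and sub-Coulomb forces are treated in \cite{NN}. The unmodified dynamics has been handled for monokinetic data \cite{Serfaty}, where the limit is a fluid equation, and for fluctuations about equilibrium \cite{DJeq}, where the limit is linear. We know of no published derivation of nonlinear kinetic solutions from that dynamics.

In this paper we obtain such a derivation by restricting the shape of the box, leaving the force untouched. The particles move in a flat torus of unit length and of volume $w\le N^{-2/7-\eps}$. Our main result (Theorem \ref{T-Main}) is the validity of \eqref{VP} in this box, for both signs of the force. It applies on any finite time interval to smooth positive data of arbitrary size that depend on one or two space variables (Corollary \ref{C-Planar}). Two-stream and Jeans unstable data are allowed.

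The microscopic dynamics is three-dimensional. For $w$ close to $N^{-2/7}$, a slab of thickness $w$ is about $N^{1/7}$ interparticle distances thick, and a tube of square section is about $N^{2/7}$ such distances wide. All close encounters are governed by the law $|x|^{-2}$, so the results on less singular forces do not apply. On the other hand, we do not solve the problem in a box of fixed size, and we do not claim that the exponent $2/7$ is optimal.

The proof follows the logarithm of the ratio between the $N$-particle distribution and $f^{\otimes N}$ along the particle flow. Its derivative is a sum over pairs, with the kernel that appears in \cite{JW,BDJ}. Integrating this kernel along characteristics reduces its singularity. This is velocity averaging \cite{GLPS}, which was brought to the present problem in \cite{DJ} and, in the $TT^*$ form that we use, in \cite{NN}. We exploit it through a corrector, as in the perturbed test function method \cite{PSV}. Two further points make the argument work. In a thin box, each small length scale contributes only $O(w)$ to the variance, so the corrector needs only a short memory. A stopping argument then allows us to discard all terms that are small in $L^1(f^{\otimes N})$. In particular, we never use any stability property of the particle flow.

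\section{Point Charges and the Mean-Field Limit}\label{S-Main}

Let $0<w_2,w_3\le1$, and set
$$
\Lambda:=\bZ\times w_2\bZ\times w_3\bZ\,,\quad\Omega:=\bR^3/\Lambda\,,\quad w:=w_2w_3\,,\quad\bD:=\Omega\times\bR^3\,.
$$
On $\Omega$, the symbol $dx$ denotes the Lebesgue measure \emph{normalized to have mass $1$}. Convolutions and $L^p(\Omega)$ norms refer to this measure. With $\Lambda^*$ the dual lattice, the periodic Coulomb potential and force are
$$
G(x):=\sum_{k\in2\pi\Lambda^*\setminus\{0\}}\frac{e^{ik\cdot x}}{|k|^2}\,,\qquad K:=\mp\grad G\,.
$$
Either sign is allowed. The function $G$ is smooth on $\Omega\setminus\{0\}$, and $G-w/(4\pi|x|)$ is smooth near the origin. Each particle thus carries the charge $w/N$, so that the mean charge density is $1$.

Consider Newton's equations for $Z=(z_1,\ldots,z_N)$, where $z_i=(x_i,v_i)\in\bD$:
\begin{equation}\label{NODE}
\dot x_i=v_i\,,\qquad\dot v_i=\frac1N\sum_{j\not=i}K(x_i-x_j)\,.
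\end{equation}
The initial data for which a collision-free solution exists on $[0,t]$ form an open set. On this set the flow $T^N_t$ is one-to-one and preserves the Lebesgue measure. We write $Z(t):=T^N_tZ(0)$ and $\mu_N(t):=\frac1N\sum_i\delta_{z_i(t)}$.

Let $f$ be a positive probability density of class $C^2$ that solves \eqref{VP} on $[0,T]\times\bD$, with $E$ and $\grad_xE$ continuous. We assume that, for some $C_0\ge1$,
\begin{equation}\label{Hyp}
\left\{
\begin{aligned}
{}&f\le C_0e^{-|v|^2/C_0}\,,\qquad|E|+|\grad_xE|\le C_0\,,
\\
&|\grad_{x,v}\log f|+|\grad^2_{x,v}\log f|\le C_0(1+|v|)^{C_0}\,.
\end{aligned}
\right.
\end{equation}
Let $\Phi_{s,t}z=(X(s;t,z),V(s;t,z))$ be the state at time $s$ of the characteristic of \eqref{VP} passing through $z$ at time $t$. Then $\Phi_{s,t}\#f(t)=f(s)$, where $\#$ denotes the push-forward.

The datum $Z(0)$ is distributed under $\bP:=f(0)^{\otimes N}$, and $\bE$ is the corresponding expectation. We denote by $P_N(t)$ the push-forward by $T^N_t$ of $\bP$, restricted to the domain of $T^N_t$. Its $m$-particle marginal is $P_{N:m}(t)$.

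\begin{theorem}\label{T-Main}
Let $\eps,\eta,T>0$ and $C_0\ge1$. There exist $c,C,N_0>0$, depending only on these four numbers, with the following property. Assume that
$$
N\ge N_0\,,\qquad w\le N^{-2/7-\eps}\,,
$$
and that $f$ satisfies \eqref{Hyp}. Then there is a symmetric Borel set $\cG\subset\bD^N$ with $\bP(\cG)\ge1-N^{-c}$, on which the solution of \eqref{NODE} exists on $[0,T]$, and such that

\smallskip
\noindent
(a) \textbf{Domination of the $N$-particle distribution} For all $t\in[0,T]$,
$$
T^N_t\#(\one_\cG\,f(0)^{\otimes N})\le N^\eta f(t)^{\otimes N}\,.
$$
(b) \textbf{Propagation of chaos} For all $t\in[0,T]$ and $1\le m\le N$,
$$
\|P_{N:m}(t)-f(t)^{\otimes m}\|_{L^1(\bD^m)}\le2N^{-c}+2\sqrt{\frac{m\log N}N}\,.
$$
(c) \textbf{Trajectories} For each $i=1,\ldots,N$,
$$
\bE\Big[\one_\cG\sup_{t\le T}\Dist\big(z_i(t),\Phi_{t,0}z_i(0)\big)\Big]\le CN^{-3/7+\eta}\,.
$$
(d) \textbf{Fluctuations} Let $\phi\in C^1([0,T]\times\bD)$, with $|\phi|+|\grad_v\phi|\le1$, solve
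\begin{equation}\label{Adjoint}
\d_t\phi+v\cdot\grad_x\phi+E\cdot\grad_v\phi+\int_\bD K(x'-x)\cdot\grad_v\phi(t,z')f(t,z')\,dz'=0\,.
\end{equation}
Then
$$
\bE\Big[\one_\cG\sup_{t\le T}\big|\la\mu_N(t)-f(t),\phi(t)\ra-\la\mu_N(0)-f(0),\phi(0)\ra\big|\Big]\le CN^{-2/3+\eta}\,.
$$
\end{theorem}

Equation \eqref{Adjoint} is the adjoint of the linearization of \eqref{VP}. After an integration by parts in $v'$, its last term is a bounded operator on $C^1_b(\bD)$, by \eqref{Hyp} and \eqref{KBounds} below. By Duhamel's formula, it therefore has a solution taking any prescribed value in $C^1_b(\bD)$ at any prescribed time.

The constant $C_0$ must not depend on the box. This is the case for solutions that are constant in the short directions.

\begin{corollary}\label{C-Planar}
Let $f^{in}(x_1,x_2,v)$ be a smooth positive probability density on $\bT^2\times\bR^3$, where $\bT=\bR/\bZ$. Assume that $f^{in}$ is bounded by a Gaussian in $v$, and that each derivative of $\log f^{in}$ grows at most polynomially in $v$. Let $f$ be the global solution of \eqref{VP} with datum $f^{in}$. Take $w_2=1$ and $w_3\le N^{-2/7-\eps}$. If $f^{in}$ does not depend on $x_2$, one may also take $w_2=w_3\le N^{-1/7-\eps}$.

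Then Theorem \ref{T-Main} applies for every $T>0$. In particular, for every $t\ge0$,
$$
\|P_{N:m}(t)-f(t)^{\otimes m}\|_{L^1}\to0\quad\hbox{ as }N\to\infty\,,\quad\hbox{ provided that }m=o(N/\log N)\,.
$$
Moreover $\sqrt N\la\mu_N(t)-f(t),\varphi\ra$ converges in law to a centered Gaussian variable, for each $\varphi\in C^1_b$ that depends only on $v$ and on the long space variables.
\end{corollary}

\begin{proof}
If $\rho$ is constant in the short directions, the Fourier series of $G$ shows that $K*\rho$ is the Poisson field on $\bT^2$ or on $\bT$. Hence $f$ does not depend on the box. It satisfies \eqref{Hyp} for every $T$, as recalled in the Appendix. Likewise, the solution of \eqref{Adjoint} with $\phi(t)=\varphi$ does not depend on the box. The last statement then follows from (d) with $\eta<1/6$ and from the central limit theorem at time $0$.
\end{proof}

The rest of the paper is the proof of Theorem \ref{T-Main}. We set
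$$
L:=\log N\,,\qquad\kappa:=\min(\eps/2,1/60)\,,\qquad\hbox{ so that }w\le N^{-2/7-2\kappa}\,.
$$
The number $N$ is always assumed large. In sections \ref{S-Kernel}--\ref{S-Corr}, constants $C$ depend only on $C_0$, and $A\lesssim B$ means $A\le CL^CB$. With $u:=\grad_v\log f$, assumption \eqref{Hyp} implies
\begin{equation}\label{uBounds}
\rho\le C\,,\qquad\int|u|^2f\,dv\le C\,,\qquad\int uf\,dv=0\,.
\end{equation}

\section{The Coulomb Kernel and Sums over Pairs}\label{S-Kernel}

Since $w_2,w_3\le1$, counting lattice points in each direction gives
\begin{equation}\label{Count}
w\,\#\{\ell\in\Lambda:\,|\ell-x|\le r\}\le(1+2r)(w_2+2r)(w_3+2r)\le C(w+r)
\end{equation}
for all $x\in\bR^3$ and $r\le10$. In what follows, $b$ runs through the dyadic numbers $2^{-n}$, $n\ge0$. Define
$$
\Theta_b(x):=\frac w{b^2}\sum_{\ell\in\Lambda}\one_{|x-\ell|\le b}\,.
$$
Unfolding the torus and using \eqref{Count}, we find
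\begin{equation}\label{Theta}
\int_\Omega\Theta_b\,dx\le Cb\,,\qquad\Theta_b\le C\frac{w+b}{b^2}\,,\qquad\int_{\Dist(x_1,\bZ)\le a}\Theta_b\,dx\le C\min(a,b)\,.
\end{equation}

\begin{lemma}\label{L-Kernel}
One has $K=K_*+\sum_bK_b$, where $|K_*|\le C$ and
$$
K_b(x)=w\sum_{\ell\in\Lambda}b^{-2}k\Big(\frac{x-\ell}b\Big)
$$
for a fixed smooth odd vector field $k$ supported in the unit ball. In particular $|K_b|+b|\grad K_b|\le C\Theta_b$. For $0<a\le1$, set $K^{\le a}:=\sum_{b\le a}K_b$ and $K^{>a}:=K-K^{\le a}$. Then
\begin{equation}\label{KBounds}
\begin{gathered}
\|K^{\le a}\|_{L^1}\le Ca\,,\qquad\|K^{>a}\|^2_{L^2}\le C\Big(\frac wa+\log\frac2a\Big)\,,\qquad\|K^{>a}\|_{L^\infty}\le\frac C{a^2}\,,
\\
\|K\|_{L^{4/3}}\le C\,,\qquad\int_{\Dist(x_1,\bZ)\le a}|K|\,dx\le Ca\log\frac2a\,.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth radial probability density on $\bR^3$ supported in the unit ball, and let $\gamma:=\frac1{4\pi|x|}*(8\chi(2\,\cdot)-\chi)$ on $\bR^3$. By Newton's theorem, $\gamma$ is supported in the unit ball. The function $w\sum_\ell b^{-1}\gamma((x-\ell)/b)$ has the Fourier coefficients $(\hat\chi(b\xi/2)-\hat\chi(b\xi))/|\xi|^2$, for $\xi\in2\pi\Lambda^*\setminus\{0\}$. Their sum over $b$ is $(1-\hat\chi(\xi))/|\xi|^2$. This gives the decomposition with $k=\mp\grad\gamma$. The Fourier coefficients of $K_*$ have modulus $|\hat\chi(\xi)|/|\xi|$, and their sum is bounded uniformly in the box because the points of $\Lambda^*$ are at mutual distance at least $1$.

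The bounds \eqref{KBounds} follow by summing \eqref{Theta} over $b$. For the second one, use
$$
\sum_{a<b\le b'}\|\Theta_b\|_{L^1}\|\Theta_{b'}\|_{L^\infty}\le C\sum_{b'>a}\frac{w+b'}{b'}\,.
$$
For the fourth one, use $\|\Theta_b\|_{L^{4/3}}\le\|\Theta_b\|_{L^1}^{3/4}\|\Theta_b\|_{L^\infty}^{1/4}\le Cb^{1/4}$.
\end{proof}

At time $t$, the notation $\|\cdot\|_p$ for a function of $n$ particles means the norm of $L^p(f(t)^{\otimes n})$. A function is \emph{canonical} if its $f(t)$-average in each variable separately is zero. For a kernel $h(z,z')$, let $\Pi h$ be the canonical kernel obtained by removing the average in $z$, and then the average in $z'$. Let $\|h\|_{op}\le\|h\|_2$ be the norm of the integral operator with kernel $h$ on $L^2(f(t))$. The map $\Pi$ does not increase $\|\cdot\|_2$ or $\|\cdot\|_{op}$, and multiplies $\|\cdot\|_1$ and $\|\cdot\|_\infty$ by at most $4$. Set
$$
U[h](Z):=\frac1N\sum_{i\not=j}h(z_i,z_j)\,.
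$$
This sum does not change if $h$ is symmetrized. By the triangle inequality and by orthogonality,
\begin{equation}\label{UBounds}
\|U[\Pi h]\|_1\le4N\|h\|_1\,,\qquad\|U[\Pi h]\|_2\le2\|h\|_2\,.
\end{equation}
We also need the following deviation inequality (see \cite{HRB} for the undecoupled form stated here).

\begin{proposition}[Gin\'e, Lata\l a and Zinn \cite{GLZ}]\label{P-GLZ}
There is a universal constant $C$ such that, for every bounded symmetric canonical kernel $h$ and every $y\ge1$, the inequality
$$
|U[h]|\le C\Big(\|h\|_2\,y^{1/2}+\|h\|_{op}\,y+\frac{\sup_z\|h(z,\cdot)\|_2}{\sqrt N}\,y^{3/2}+\frac{\|h\|_\infty}N\,y^2\Big)
$$
holds outside a set of $f(t)^{\otimes N}$-measure at most $Ce^{-y}$.
\end{proposition}

\section{Encounters of Characteristics}\label{S-Enc}

In this section, characteristics are lifted to $\bR^3$. The field $E$ is periodic and Lipschitz continuous. Hence, for any two characteristics $X,X'$ and any $\ell\in\Lambda$,
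\begin{equation}\label{Tidal}
\zeta:=X-X'-\ell\quad\hbox{ satisfies }\quad|\ddot\zeta|\le C_0|\zeta|\,.
\end{equation}

The first lemma bounds the probability of an encounter at a given later or earlier time.

\begin{lemma}\label{L-Disp}
Let $s,s'\in[0,T]$ with $r:=|s-s'|\le1/L$. For $z=(x,v)$ with $|v|\le3L$, and $x'\in\Omega$, one has
$$
\int_{|v'|\le3L}\Theta_b\big(X(s';s,z)-X(s';s,x',v')\big)f(s,x',v')\,dv'\lesssim\frac{b\,(w+b+r)}{(b+r)^3}\,.
$$
The integral vanishes unless $\Dist(x_1-x'_1,\bZ)\le b+8Lr$.
\end{lemma}

\begin{proof}
The relative velocity stays below $8L$. Hence only the points $\ell$ within distance $b+8Lr$ of $x-x'$ contribute to $\Theta_b$, which proves the last statement. For $r\le b$, the bound follows from \eqref{Theta} and $\rho\le C$.

Let $r>b$. Applying \eqref{Tidal} to two characteristics issued from $x'$ gives
$$
|X(s';s,x',v')-X(s';s,x',v'')|\ge\tfrac12r|v'-v''|\,.
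$$
So the velocities $v'$ for which a given $\ell$ contributes form a set of diameter at most $4b/r$. Each $\ell$ therefore contributes at most $Cwb^{-2}(b/r)^3$, and we conclude with \eqref{Count}.
\end{proof}

The second lemma concerns a single encounter, however slow.

\begin{lemma}\label{L-Pass}
If $\zeta$ satisfies \eqref{Tidal} on an interval $I$ of length at most $1/L$, then
$$
\int_I(b+|\dot\zeta|)\one_{|\zeta|\le b}\,ds\le10\,b\,.
$$
\end{lemma}

\begin{proof}
We may assume that $|\zeta(s_0)|\le b$ for some $s_0\in I$. Set $\nu:=\dot\zeta(s_0)$. By Gronwall's lemma, $|\dot\zeta-\nu|\le\frac14(b+|\nu|)$ on $I$. If $|\nu|\le b$, the integrand is at most $3b$. Otherwise, the component of $\dot\zeta$ along $\nu$ is at least $|\nu|/2$. The time spent in the ball is then at most $4b/|\nu|$, and the integrand is at most $5|\nu|/2$.
\end{proof}

\section{Entropy Production and its Corrector}\label{S-Corr}

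Along a solution of \eqref{NODE}, define
$$
W(t):=\log\frac{f(0)^{\otimes N}(Z(0))}{f(t)^{\otimes N}(Z(t))}\,.
$$
By Liouville's theorem, $e^{W(t)}$ is the ratio of $P_N(t)$ to $f(t)^{\otimes N}$ at the point $Z(t)$. The aim of this section is the following proposition.

\begin{proposition}\label{P-Key}
There exist a constant $C_1\ge1$ depending only on $C_0$, a kernel $h(t,z,z')$, and a Borel function $R(t,Z)\ge0$ with the following properties.

\smallskip
\noindent
(a) Every solution of \eqref{NODE} on $[0,t]\subset[0,T]$ satisfies
$$
W(t)\le1+t+\int_0^t(U[h]+R)(s,Z(s))\,ds\,.
$$
(b) For all $t\in[0,T]$ and $\sqrt L\le y\le L^2$,
$$
\|R\|_1\le N^{-\kappa/3}\,,\qquad\|U[h]\|_2\le L\,,\qquad f(t)^{\otimes N}\big(\{U[h]>C_1y\}\big)\le Ce^{-y}\,.
$$
\end{proposition}

Let $\cL_0:=\d_t+\sum_i(v_i\cdot\grad_{x_i}+E(t,x_i)\cdot\grad_{v_i})$ be the derivative along the characteristics, for any number of particles. The derivative along \eqref{NODE} is
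$$
\cL_N=\cL_0+\sum_{i=1}^ND_i\cdot\grad_{v_i}\,,\qquad D_i:=\frac1N\sum_{j\not=i}K(x_i-x_j)-E(t,x_i)\,.
$$
Since $\cL_0\log f=0$, one has $\dot W=-\sum_iu(z_i)\cdot D_i$. By \eqref{uBounds}, the kernel $-u(z)\cdot(K(x-x')-E(x))$ is the image of $-u(z)\cdot K(x-x')$ under $\Pi$. Symmetrizing, and using that $K$ is odd, we obtain
\begin{equation}\label{dW}
\dot W=U[\Pi A]+\frac1N\sum_iu(z_i)\cdot E(x_i)\,,\qquad A:=-\tfrac12(u(z)-u(z'))\cdot K(x-x')\,.
\end{equation}

Let $\psi$ be a smooth function of $v$ with $0\le\psi\le1$ and $|\grad\psi|\le1$, equal to $1$ for $|v|\le L$ and to $0$ for $|v|\ge2L$. Set
$$
A_b:=-\tfrac12\psi(v)\psi(v')\,(u(z)-u(z'))\cdot K_b(x-x')\,,
$$
and define $A^{\le a}$ and $A^{>a}$ in the same way from $K^{\le a}$ and $K^{>a}$. We use three thresholds,
$$
b_0:=N^{-1-\kappa}\,,\qquad b_1:=N^{-1/20}\,,\qquad b_2:=L^{-p}\,.
$$
The exponent $p\ge3$ will be chosen in terms of $C_0$. The constants in Lemmas \ref{L-Corr} and \ref{L-Scale} do not depend on it. To each dyadic $b\in(b_0,b_2]$ we associate the memory time
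$$
\tau:=\tau_0+b^{2/3}\,,\qquad\tau_0:=N^{-2/7-\kappa}\,.
$$
Notice that $\max(w,b)\le\tau\le1/L$. The corrector at scale $b$ is
$$
g_b(t,z,z'):=\int_0^{\min(t,\tau)}\Big(1-\frac s\tau\Big)(\Pi A_b)(t-s,\Phi_{t-s,t}z,\Phi_{t-s,t}z')\,ds\,.
$$
Let $r_b$ be the same integral with the weight $1-s/\tau$ replaced by $1/\tau$. The kernel $g_b$ is symmetric and of class $C^1$, and
\begin{equation}\label{L0g}
\cL_0g_b=\Pi A_b-r_b\,,\qquad g_b|_{t=0}=0\,.
\end{equation}
Denote by $\tilde g_b$ and $\tilde r_b$ the same integrals with $A_b$ in place of $\Pi A_b$. Since $\Phi_{s,t}\#f(t)=f(s)$, one has $g_b=\Pi\tilde g_b$ and $r_b=\Pi\tilde r_b$. Finally, set $q_b(z,z'):=\grad_vg_b(z,z')$ and $\tilde q_b:=\grad_v\tilde g_b$. Then
\begin{equation}\label{qb}
q_b(z,z')=\tilde q_b(z,z')-\int\tilde q_b(z,z'')f(t,z'')\,dz''\,.
\end{equation}

\begin{lemma}\label{L-Corr}
For $b_0<b\le b_2$, uniformly in $t\in[0,T]$,
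\begin{gather}
\|g_b\|_2+\tau\|r_b\|_2+\frac b\tau\|q_b\|_2\lesssim\sqrt{\tau(w+b)}\,,\label{EstL2}
\\
\sup_z\|g_b(z,\cdot)\|_1\lesssim1\,,\qquad\|q_b\|_1\lesssim\tau^2\,,\qquad\big\|\,|K(x-x')|\,|q_b|\,\big\|_1\lesssim\tau\,,\label{EstL1}
\\
\|g_b\|_\infty\lesssim\frac\tau b\,,\qquad\|r_b\|_\infty\lesssim b^{-2}\,,\qquad\|q_b\|_\infty\lesssim b^{-3}\,.\label{EstSup}
\end{gather}
\end{lemma}

\begin{proof}
All time integrals below are over $0\le s\le\min(t,\tau)$. Let $X,X'$ be the characteristics through $z,z'$ at time $t$. If the integrand of $\tilde g_b$ or its gradient is nonzero for some $s$, then both velocities stay below $3L$ on the whole interval. Let $J(s):=\Theta_b(X(t-s)-X'(t-s))$ when they do, and $J(s):=0$ otherwise. Since $|\d_vX(t-s)|\le Cs$ and $|\d_vV(t-s)|\le C$, assumption \eqref{Hyp} and Lemma \ref{L-Kernel} give
\begin{equation}\label{Major}
|\tilde g_b|+\tau|\tilde r_b|\lesssim\int J(s)\,ds\,,\qquad|\tilde q_b|\lesssim\int\Big(1+\frac sb\Big)J(s)\,ds\,.
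\end{equation}

For $s<s'$, take the states at time $t-s$ as integration variables. Integrating first in $v'$ by Lemma \ref{L-Disp}, and then using \eqref{Theta}, we find
$$
\|J(s)J(s')\|_1\lesssim b\cdot\frac{b\,(w+b+s'-s)}{(b+s'-s)^3}\,.
$$
Therefore
$$
\Big\|\int J(s)\,ds\Big\|_2^2\lesssim\tau b^2\int_0^\infty\frac{w+b+r}{(b+r)^3}\,dr\le\tau(w+b)\,.
$$
With \eqref{qb}, \eqref{Major} and $b\le\tau$, this proves \eqref{EstL2}.

Changing variables in $z'$ alone gives $\sup_z\int J(s)f(t,z')\,dz'\le Cb$. This yields the first two bounds in \eqref{EstL1}, and shows that the last term of \eqref{qb} is $\lesssim\tau^2$ pointwise. To handle the term $\tilde q_b$ in the third bound, combine both statements of Lemma \ref{L-Disp} with the last inequality in \eqref{KBounds}:
$$
\big\|\,|K|\,|\tilde q_b|\,\big\|_1\lesssim\int_0^\tau\Big(1+\frac sb\Big)\frac{b\,(w+b+s)}{(b+s)^3}\,(b+s)\,ds=\int_0^\tau\frac{w+b+s}{b+s}\,ds\lesssim\tau\,.
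$$

The last two bounds in \eqref{EstSup} follow from $\Theta_b\le Cb^{-2}$. For the first one, we use the difference $u(z)-u(z')$ in $A_b$. As $u$ is periodic, \eqref{Hyp} implies
$$
|A_b|\lesssim\frac w{b^2}\sum_{\ell\in\Lambda}(b+|v-v'|)\one_{|x-x'-\ell|\le b}\,.
$$
By Lemma \ref{L-Pass}, each $\ell$ contributes $\lesssim w/b$ to $|\tilde g_b|$. Only the points $\ell$ within distance $b+8L\tau$ of $x-x'$ contribute. By \eqref{Count}, $|\tilde g_b|\lesssim(w+b+\tau)/b\le3\tau/b$.
\end{proof}

The particles do not follow the characteristics exactly. The next lemma estimates the resulting error, and is the origin of the exponent $2/7$.

\begin{lemma}\label{L-Scale}
For $b_0<b\le b_2$, one has
$$
U[\Pi A_b]=\cL_NU[g_b]+U[h_b]-B_b-S_b\,,
$$
where $h_b$ is canonical and
\begin{gather}
\|h_b\|_2\lesssim N^{-\kappa/2}+b^{1/6}\,,\qquad\|h_b\|_\infty\lesssim b^{-2}\,,\label{Esth}
\\
\|S_b\|_1\lesssim N^{-\kappa}\,,\qquad\|B_b\|_1\lesssim\tau\,,\qquad\|B_b-m_b\|_1\lesssim N^{-1/4}b^{-3}\,.\label{EstB}
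\end{gather}
Here $m_b(t)$ is the mean of $B_b$ under $f(t)^{\otimes N}$.
\end{lemma}

\begin{proof}
By \eqref{L0g},
$$
U[\Pi A_b]=\cL_NU[g_b]+U[r_b]-\frac2N\sum_{i\not=j}D_i\cdot q_b(z_i,z_j)\,.
$$
For $j\not=i$, write
$$
D_i=\frac1N\big(K(x_i-x_j)-2E(x_i)\big)+\frac1N\sum_{k\not=i,j}\big(K(x_i-x_k)-E(x_i)\big)\,.
$$

\smallskip
\noindent
\textit{Terms with two particles.} The first part of $D_i$ produces
$$
B_b:=\frac2{N^2}\sum_{i\not=j}\beta(z_i,z_j)\,,\qquad\beta(z,z'):=(K(x-x')-2E(x))\cdot q_b(z,z')\,.
$$
By \eqref{EstL1}, $\|B_b\|_1\lesssim\tau$. Up to a bounded factor, $B_b$ is the average, over all permutations of the particles, of the arithmetic mean of $\lfloor N/2\rfloor$ independent copies of $\beta$. The von Bahr-Esseen inequality \cite{vBE} states that $\|\sum Y_k\|_{4/3}^{4/3}\le2\sum\|Y_k\|_{4/3}^{4/3}$ for independent centered variables $Y_k$. Hence, by \eqref{KBounds} and \eqref{EstSup},
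$$
\|B_b-m_b\|_1\le CN^{-1/4}\|\beta\|_{4/3}\lesssim N^{-1/4}b^{-3}\,.
$$

\smallskip
\noindent
\textit{Terms with three particles.} Split $K$ at the scale $a:=N^{-1-\kappa}\tau^{-2}\in(N^{-2},1)$. The part $K^{\le a}$ gives a term of $L^1$ norm at most
$$
CN\|K^{\le a}\|_{L^1}\|q_b\|_1\lesssim Na\tau^2=N^{-\kappa}\,.
$$
We put this term in $S_b$. The part $K^{>a}$ gives $2N^{-2}\sum H(z_i,z_j,z_k)$, the sum being over distinct indices, with
$$
H(z_1,z_2,z_3):=\big(K^{>a}(x_1-x_3)-K^{>a}*\rho(x_1)\big)\cdot q_b(z_1,z_2)\,.
$$
This function has zero average in $z_2$, by \eqref{qb}, and in $z_3$. Let $\bar H(z_2,z_3)$ be its average in $z_1$. Then $H-\bar H$ and $\bar H$ are canonical.

The contribution of $H-\bar H$ is also put in $S_b$. By orthogonality, \eqref{KBounds} and \eqref{EstL2}, its squared $L^2$ norm is at most
\begin{equation}\label{Triple}
\frac CN\|K^{>a}\|_{L^2}^2\|q_b\|_2^2\lesssim\Big(\frac1N+N^\kappa w\tau^2\Big)\frac{\tau^3(w+b)}{b^2}\,.
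\end{equation}
If $b^{2/3}\ge\tau_0$, then $\tau^3\le8b^2$ and \eqref{Triple} is $\lesssim N^{-2/7}$. Otherwise $\tau\le2\tau_0$ and $b_0<b\le\tau_0^{3/2}\le N^{-2/7-2\kappa}$. In that case \eqref{Triple} is
$$
\lesssim\big(N^{-1}+N^{-6/7-3\kappa}\big)N^{6/7-3\kappa}\le N^{-1/7}+N^{-6\kappa}\,.
$$
In both cases, $\|S_b\|_1\lesssim N^{-\kappa}$.

The contribution of $\bar H$ is $\frac{2(N-2)}NU[\bar H]$, and we set $h_b:=r_b-\frac{2(N-2)}N\bar H$. Integrating by parts in $v_1$ shows that $\bar H$ is obtained by removing the average in $z_3$ from
$$
-\int_\Omega K^{>a}(x_1-x_3)\cdot\sigma(x_1,z_2)\,dx_1\,,\qquad\sigma(x_1,z_2):=\int u(z_1)g_b(z_1,z_2)f(z_1)\,dv_1\,.
$$
By \eqref{uBounds}, $|\sigma|^2\le C\int g_b^2f(z_1)\,dv_1$. Since $\|K^{>a}\|_{L^1}\le C$, Young's inequality gives $\|\bar H\|_2\le C\|g_b\|_2$ and $\|\bar H\|_\infty\le C\|g_b\|_\infty$. Now \eqref{Esth} follows from Lemma \ref{L-Corr}, because $(w+b)/\tau\le N^{-\kappa}+b^{1/3}$.
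\end{proof}

\begin{proof}[Proof of Proposition \ref{P-Key}]
Set
$$
g:=\sum_{b_0<b\le b_2}g_b\,,\qquad\Gamma:=U[g]\,,\qquad h:=\Pi A^{>b_2}+\sum_{b_1<b\le b_2}h_b\,,\qquad m:=\sum_{b_1<b\le b_2}m_b\,,
$$
and replace $h$ by its symmetrization. These sums have at most $CL$ terms. By \eqref{EstL2}, \eqref{Esth} and \eqref{EstB}, we can fix $p$, depending only on $C_0$, so that
\begin{equation}\label{Choicep}
\|g\|_2\le L^{-2}\,,\qquad\sum_{b_1<b\le b_2}\|h_b\|_2\le1\,,\qquad|m|\le1\,.
\end{equation}

\smallskip
\noindent
\textit{Step 1: the remainder.} By \eqref{dW} and Lemma \ref{L-Scale},
\begin{equation}\label{dW2}
\dot W=\cL_N\Gamma+U[h]-m+R_0\,,
\end{equation}
where $R_0$ is the sum of the following terms.
\begin{itemize}
\item The last sum in \eqref{dW}. It is centered, so its $L^2$ norm is at most $CN^{-1/2}$.
\item $U[\Pi((1-\psi(v)\psi(v'))A)]$. Its $L^1$ norm is at most $CNe^{-L^2/C}$, by \eqref{Hyp} and \eqref{UBounds}.
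\item $U[\Pi A^{\le b_0}]$. Its $L^1$ norm is $\lesssim Nb_0=N^{-\kappa}$.
\item The terms $-S_b$, of $L^1$ norm $\lesssim N^{-\kappa}$.
\item For $b\le b_1$, the terms $U[h_b]-B_b$, of $L^1$ norm $\lesssim N^{-\kappa/2}+N^{-1/120}$.
\item For $b>b_1$, the terms $m_b-B_b$, of $L^1$ norm $\lesssim N^{-1/10}$.
\end{itemize}
Since $\kappa\le1/60$, we conclude that $\|R_0\|_1\lesssim N^{-\kappa/2}$.

\smallskip
\noindent
\textit{Step 2: the corrector.} By \eqref{EstSup},
$$
\frac{\|g\|_\infty}N\lesssim\frac{\tau_0}{Nb_0}+\frac1{Nb_0^{1/3}}\le2N^{-2/7}\,.
$$
With \eqref{EstL1}, this also gives $N^{-1}\sup_z\|g(z,\cdot)\|_2^2\lesssim N^{-2/7}$. Using \eqref{Choicep} and Proposition \ref{P-GLZ} with $y=L^{3/2}$, we obtain
$$
f(t)^{\otimes N}(\{\Gamma>1\})\le Ce^{-L^{3/2}}\,.
$$
On the other hand, \eqref{L0g} and \eqref{EstSup} show that $|\cL_N\Gamma|\le N^C(1+\sum_{i\not=j}|K(x_i-x_j)|)$. Hence $\|\cL_N\Gamma\|_{4/3}\le N^C$. By H\"older's inequality, the function $R_1:=|\cL_N\Gamma|\one_{\Gamma>1}$ satisfies $\|R_1\|_1\le N^{-1}$.

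Since $\Gamma$ vanishes at $t=0$, differentiating $(\Gamma-1)_+$ along a solution gives
$$
\Gamma(t,Z(t))\le1+\int_0^tR_1(s,Z(s))\,ds\,.
$$
Together with \eqref{dW2}, this proves (a) and the first bound in (b), with $R:=|R_0|+R_1$.

\smallskip
\noindent
\textit{Step 3: the large scales.} By \eqref{uBounds} and \eqref{KBounds},
$$
\|A^{>b_2}\|_2^2\le C\|K^{>b_2}\|_{L^2}^2\le C\log L\,.
$$
For $\varphi\in L^2(f(t))$, the functions $\int|\varphi||u|f\,dv$ and $\int|\varphi|f\,dv$ have $L^2(\Omega)$ norm at most $C\|\varphi\|_2$, again by \eqref{uBounds}. Young's inequality then gives $\|A^{>b_2}\|_{op}\le C\|K^{>b_2}\|_{L^1}\le C$. With \eqref{Esth} and \eqref{Choicep}, we get
$$
\|h\|_2^2\le C\log L\,,\qquad\|h\|_{op}\le C\,,\qquad\|h\|_\infty\le N^{1/5}\,.
$$
The last two bounds in (b) follow from \eqref{UBounds} and Proposition \ref{P-GLZ}.
\end{proof}

\section{Domination of the $N$-Particle Distribution}\label{S-Stop}

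The bounds in Proposition \ref{P-Key} (b) hold under $f(t)^{\otimes N}$. They remain usable for the particle system as long as $W$ is not too large, and they then prevent $W$ from becoming large. From now on, constants may also depend on $T$. Since decreasing $\eta$ strengthens Theorem \ref{T-Main}, we assume that $\eta\le\kappa/6$.

\begin{proof}[Proof of statement (a)]
Set $M(t):=\eta Le^{4C_1(t-T)}$. Let $\cG_t$ be the set of initial data for which the solution exists on $[0,t]$ and satisfies $W(s)\le M(s)$ for all $s\le t$. This is a symmetric Borel set, and it decreases with $t$. On $\cG_t$ one has $f(0)^{\otimes N}(Z(0))\le e^{M(t)}f(t)^{\otimes N}(Z(t))$. As $T^N_t$ is one-to-one and preserves the Lebesgue measure, it follows that
\begin{equation}\label{Transfer}
\bE[\one_{\cG_t}F(Z(t))]\le e^{M(t)}\int F\,f(t)^{\otimes N}\quad\hbox{ for every Borel function }F\ge0\,.
\end{equation}
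Since $e^{M(t)}\le N^\eta$, it suffices to take $\cG:=\cG_T$ and to prove that $\bP(\cG_T)\ge1-N^{-c}$.

Let $t^*\in[0,T]$ be the supremum of the times $t$ such that $Z(0)\in\cG_t$, and let
$$
R':=R+\big(U[h]-4C_1M(t)\big)_+\,.
$$
By Proposition \ref{P-Key} (b) with $y=4M(t)$ and the Cauchy-Schwarz inequality,
$$
\|R'\|_1\le N^{-\kappa/3}+CLe^{-2M(t)}\,.
$$
Hence, by \eqref{Transfer},
$$
\bE\int_0^{t^*}R'(t,Z(t))\,dt\le T\big(N^{\eta-\kappa/3}+CLe^{-M(0)}\big)\le N^{-c}\,,\qquad c:=\tfrac12\eta e^{-4C_1T}\,.
$$
Similarly, $\int_0^{t^*}|K(x_i-x_j)|\,dt$ has finite expectation for all $i\not=j$. Thus, with probability at least $1-N^{-c}$,
\begin{equation}\label{Event}
\int_0^{t^*}R'(t,Z(t))\,dt\le1\,,\qquad\sum_{i\not=j}\int_0^{t^*}|K(x_i-x_j)|\,dt<\infty\,.
\end{equation}

Consider an initial datum satisfying \eqref{Event}. By the second condition, the velocities and positions have limits as $t\uparrow t^*$. If two limiting positions coincided, the distance between those particles would be $O(t^*-t)$. The second integral in \eqref{Event} would then diverge, since $|K(x)|\sim w/(4\pi|x|^2)$ at the origin. Therefore the solution extends beyond $t^*$. By Proposition \ref{P-Key} (a), for $t\le t^*$,
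$$
W(t)\le2+T+4C_1\int_0^tM(s)\,ds=2+T+M(t)-M(0)\le M(t)-1\,.
$$
By continuity of $W$, this forces $t^*=T$ and $Z(0)\in\cG_T$.
\end{proof}

\section{Marginals, Trajectories and Empirical Measures}\label{S-Conseq}

\begin{proof}[Proof of statement (b)]
Let $Q$ be the law of $Z(t)$ conditioned on $\cG$. It is symmetric, and $\|P_N(t)-Q\|_{L^1}\le2N^{-c}$. By (a), $Q\le2N^\eta f(t)^{\otimes N}$, so the relative entropy of $Q$ with respect to $f(t)^{\otimes N}$ is at most $L$. Relative entropy with respect to a product measure is superadditive. The $m$-particle marginal of $Q$ thus has relative entropy at most $L/\lfloor N/m\rfloor\le2mL/N$ with respect to $f(t)^{\otimes m}$. The conclusion follows from Pinsker's inequality.
\end{proof}

\begin{proof}[Proof of statement (c)]
By Gronwall's lemma, the distance in (c) is at most $C\int_0^T|D_i(t,Z(t))|\,dt$. Split $K$ at the scale $a=N^{-3/7}$. Conditionally on $z_i$, the terms $K^{>a}(x_i-x_j)-K^{>a}*\rho(x_i)$ are independent and centered under $f(t)^{\otimes N}$. By \eqref{KBounds},
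$$
\|D_i\|_1\le C\big(a+N^{-1/2}\|K^{>a}\|_{L^2}+N^{-1}\big)\le CN^{-3/7}\,.
$$
It remains to apply (a).
\end{proof}

\begin{proof}[Proof of statement (d)]
Set $F(z,z'):=\grad_v\phi(z)\cdot K(x-x')$, and let $\bar F(z')$ be its $f(t)$-average in $z$. Equation \eqref{Adjoint} reads $\cL_0\phi+\bar F=0$. Hence
$$
\frac d{dt}\la\mu_N-f,\phi\ra=-\la\mu_N-f,\bar F\ra+\frac1N\sum_i\grad_v\phi(z_i)\cdot D_i\,.
$$
Moreover
$$
\grad_v\phi(z)\cdot(K(x-x')-E(x))=\Pi F(z,z')+\bar F(z')-\la f,\bar F\ra\,.
$$
Since $\bar F$ and $E$ are bounded, we obtain
$$
\Big|\frac d{dt}\la\mu_N-f,\phi\ra\Big|\le\frac{|U[\Pi F]|+C}N\,.
$$
Splitting $K$ at the scale $a=N^{-2/3}$ and using \eqref{KBounds} and \eqref{UBounds} gives
$$
\|U[\Pi F]\|_1\le C\big(Na+\|K^{>a}\|_{L^2}\big)\le CN^{1/3}\,.
$$
We integrate in time and apply (a).
\end{proof}

To conclude, let us indicate where the method stops. The term $r_b$ is small only if the memory time $\tau$ is much longer than the volume $w$. The term \eqref{Triple} is small only if $\tau$ is short enough for the characteristics to predict encounters at distance $1/N$. For $\tau$ close to $w$, the second requirement is $w^7N^2\ll1$. Treating a box of fixed size along these lines would require predicting such encounters over times of order $1$.

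\section{Appendix: Solutions with Planar Symmetry}

We recall why the data of Corollary \ref{C-Planar} give global solutions satisfying \eqref{Hyp}. The variable $v_3$ is only a parameter, so this is the classical two-dimensional theory of Ukai and Okabe \cite{UO}, in the periodic setting. The a priori bounds are as follows, with constants depending on $f^{in}$ and $T$.

Let $\theta(t):=\int_0^t\|E(s)\|_{L^\infty}ds$. Along characteristics, $v_3$ is constant and $(v_1,v_2)$ changes by at most $\theta$. The Gaussian bound on $f^{in}$ then gives $\|\rho\|_{L^\infty}\le C(1+\theta)^2$. On $\bT^2$ one has $\|E\|_{L^\infty}\le C\|\rho\|_{L^1}^{1/2}\|\rho\|_{L^\infty}^{1/2}$, so $\dot\theta\le C(1+\theta)$. Thus $E$ and $\rho$ are bounded on $[0,T]$, and $f$ is bounded by a Gaussian. Next,
$$
\|\grad E\|_{L^\infty}\le C\log(2+\|\grad\rho\|_{L^\infty})\,,\qquad\|\grad\rho(t)\|_{L^\infty}\le C\exp\Big(C\int_0^t\|\grad E(s)\|_{L^\infty}ds\Big)\,.
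$$
By Gronwall's lemma, $\grad E$ and $\grad\rho$ are bounded. By Schauder's estimates, $E$ is then bounded in $C^{1,1/2}$. The same follows for the derivatives of the flow in $C^{0,1/2}$ and for $\rho$ in $C^{1,1/2}$, so that $E$ is bounded in $C^{2,1/2}$. Iterating shows that the solution is smooth. In particular, the first and second derivatives of $\Phi_{0,t}$ are bounded. Since $\log f(t)=(\log f^{in})\circ\Phi_{0,t}$, this gives \eqref{Hyp}.

\end{document}
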